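\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{pro}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\EE}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CA}{\mathcal A}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\proof}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1} }

\title{The additivity principle for the heat current of an anharmonic chain with conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
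\maketitle

\begin{abstract}
We study the large deviations of the heat flowing through a chain of anharmonic oscillators, perturbed by a local energy conserving noise and placed between two Langevin thermostats at arbitrary temperatures. For a chain of length $N$ observed during a time $t\gg N^2$, we prove that the cumulant generating function of the heat is given by the additivity formula of Bodineau and Derrida, on the whole interval $(-1/T_R,1/T_L)$. The interaction is any uniformly convex potential with bounded Hessian, and the noise has any positive strength. Fourier's law is a consequence.
\end{abstract}

\section{Introduction}

Let $Q_t$ be the heat which crosses a diffusive conductor of length $N$ during a long time $t$. The additivity principle \cite{BD} predicts that $\log\EE e^{\lambda Q_t}\simeq (t/N)\CF(\lambda)$, with
\begin{equation}\label{F}
\CF(\lambda)=\sup_{J,\,T(\cdot)}\Big\{\lambda J-\int_0^1\frac{\big(J+\kappa(T)T'\big)^2}{4\kappa(T)T^2}\,dx\Big\}.
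\end{equation}
Here $\kappa$ is the conductivity, $J$ is a real number, and $T(\cdot)$ is a positive $H^1$ profile joining the temperatures $T_L$ and $T_R$ of the reservoirs. The prediction rests on two hypotheses. The first is that the system obeys the macroscopic fluctuation theory \cite{BDGJL}. The second is that the optimal profiles do not depend on time, which can fail on a ring \cite{BDGJL,BD2}. Neither has been established in general, see the recent discussion in \cite{BD3}.

Bodineau and Lefevere \cite{BL} brought these questions to chains of oscillators. They decomposed the Donsker--Varadhan functional by means of time reversal, and obtained the Gaussian form which underlies (\ref{F}) for a harmonic ring with a thermostat at each site. They singled out the current large deviations of anharmonic chains as the main open problem.

There are three obstacles. Anharmonic chains are non-gradient systems. For the noisy chain of Olla and Sasada \cite{OS}, the method of Varadhan \cite{V} gives the equilibrium fluctuations when the potential is close to harmonic, but the nonlinear regime is left open there. Next, the energy has only exponential tails while the mobility grows like $T^2$. This defeats the usual proofs of large deviations, such as \cite{Q}, already for gradient models of heat conduction \cite{BGLe,PRV}, and it produces pathologies in higher dimension \cite{He}. Finally, the time should be allowed to diverge before $N$. Joint limits of this kind have been treated for exclusion processes \cite{BGLa}, where the density is bounded.

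In this paper we prove (\ref{F}) for anharmonic chains with a noise of the Olla--Sasada type (Theorem \ref{main}). We know of no earlier derivation of (\ref{F}) for an anharmonic chain. As in \cite{OS}, the chain is unpinned and the noise acts on positions as well as on momenta. We do not treat a noise acting on momenta only, nor a purely Hamiltonian bulk.

\medskip

In section \ref{s:model} we introduce the dynamics and its conductivity. In section \ref{s:functional} we decompose the large deviation functional along the lines of \cite{BL}, and we write an entropy balance for the two ends of the chain. This balance bounds the heat carried by states of very high energy, with the sharp constants $1/T_L$ and $1/T_R$. In section \ref{s:limit} we describe the states whose cost is of order $1/N$. The theorem is stated and proved in section \ref{s:current}. The Appendix contains the characterization of closed forms needed by the non-gradient method, with a proof which avoids the spectral gap estimate of \cite{OS}.

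\section{Model}\label{s:model}

\subsection{Hamiltonian dynamics}

We consider atoms of unit mass with positions $q_a$ and momenta $p_a$ in $\R^d$, $d\ge1$. We set $r_a=q_a-q_{a-1}$ with $q_0=0$, and the last atom is free. The Hamiltonian is $H=\sum_a |p_a|^2/2+U(r_a)$, where $U$ is smooth and
\begin{equation}\label{U}
U(0)=0,\qquad \nabla U(0)=0,\qquad 0<c_-\le \operatorname{Hess}U\le c_+<\infty .
\end{equation}
The atoms are grouped in $N$ cells of $k_0$ consecutive atoms, where $k_0$ is fixed and $dk_0\ge3$. One can take $k_0=1$ in three dimensions and $k_0=3$ for the scalar chain. The stretches and momenta of cell $n$ form a vector $z_n\in\R^D$, $D=2dk_0\ge6$, with energy $e_n=e(z_n)$. By (\ref{U}), the quantities $e_n$, $|z_n|^2$, $|\nabla e(z_n)|^2$ and $W_n=z_n\cdot\nabla e(z_n)$ are comparable. The Gibbs measure at temperature $T=1/\beta$ is a product measure $\rho_T$. Its expectation is $E_T$, and $\bar e(T)=E_Te$. We write $\lesssim$ for an inequality up to a constant independent of $N$ and $t$.

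The scalar coordinates $z^i$ are ordered along the chain, and $y^i=\partial_iH$. An {\it edge} is a pair $b=(i,l)$, $i<l$, of coordinates belonging to the same cell or to adjacent cells. The vector field
$$X_b=X_{il}=y^l\partial_i-y^i\partial_l$$
is divergence free and conserves $H$. By (\ref{U}), its orbits are closed curves with uniformly bounded periods. The Liouville operator is $\sum_b a_bX_b$, where $a_b=1$ if $b$ joins corresponding components of $r_a$ and $p_a$, or of $p_a$ and $r_{a+1}$, and $a_b=0$ otherwise.

We shall often use the radial field $Z_n=W_n^{-1}z_n\cdot\partial_{z_n}$. It satisfies $Z_ne_n=1$ and $|\dv Z_n|\lesssim 1/e_n$. For $i$ in cell $n$ or in an adjacent cell,
\begin{equation}\label{Z}
\partial_i-y^iZ_n=\sum_{l\in n}\frac{z^l}{W_n}X_{il},\qquad\qquad
Z_n-Z_{n+1}=\sum_{i\in n,\ l\in n+1}\frac{z^iz^l}{W_nW_{n+1}}X_{il}.
\end{equation}

\subsection{Conservative noise and heat at the boundary}

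Fix $\gamma>0$ and $T_L\ge T_R>0$. To each component $p$ of the momentum of the first atom we associate an extra index $b$, called a left thermostat, with $X_b=\sqrt{T_L}\,\partial_p$, $\pi_b=p/\sqrt{T_L}$ and $a_b=0$. Right thermostats are attached in the same way to the last atom. On edges we set $\pi_b=0$. The generator is
$$L=\sum_b\big(a_bX_b+\gamma X_b^2-\gamma\pi_bX_b\big).$$
The bulk dynamics conserves the energy. The noise of \cite{OS} keeps only the edges with $a_b=1$. In Stratonovich form,
$$dz=\sum_bX_b(z)\circ d\omega_b,\qquad d\omega_b=(a_b-\gamma\pi_b)\,d\tau+\sqrt{2\gamma}\,dB_b ,$$
with independent Brownian motions $B_b$. We denote by $\PP$ the law of $(z,\omega)$ on $[0,t]$ when the initial law is $\rho_{T_R}$. The heat received from the left and the heat delivered to the right are
$$Q_t=\sum_{b\ \rm left}\int_0^tX_bH\circ d\omega_b,\qquad Q'_t=-\sum_{b\ \rm right}\int_0^tX_bH\circ d\omega_b ,$$
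so that $Q_t-Q_t'=H_t-H_0$. By It\^o's formula, $Q_t$ and $\sup_{\tau\le t}H_\tau$ have moments of all orders.

\subsection{The generalized detailed balance}

Let $\PP^-$ be the law obtained by changing $a_b$ into $-a_b$, and let $\hat\PP$ be its image under time reversal. Then
\begin{equation}\label{GC}
\frac{d\PP}{d\hat\PP}=e^{\Delta Q_t},\qquad \Delta=\beta_R-\beta_L .
\end{equation}
Indeed, when the $\omega_b$ have no drift, the generator $\gamma\sum_b(X_b+\partial_{\omega_b})^2$ is symmetric for the Lebesgue measure. Comparing $\PP$ and $\PP^-$ to this reversible process by Girsanov's formula gives the ratio $\exp(\beta_R(H_t-H_0)-\beta_LQ_t+\beta_RQ'_t)$, which is (\ref{GC}). This is the usual source of the Gallavotti--Cohen symmetry \cite{LS,BL}.

\subsection{The conductivity}\label{s:cond}

We define $\kappa$ by the cell problem of the non-gradient method, which is the variational form of the Green--Kubo formula \cite{V,OS}. On the infinite chain, let $B_n$ be the set of edges whose first coordinate is in cell $n$. Let $\CH_T$ be the Hilbert space of translation covariant families $\alpha=(\alpha_b)$ of functions, with $(\alpha,\alpha')=\sum_{b\in B_0}E_T\,\alpha_b\alpha'_b$. A finite family is identified with the sum of its translates. For a local function $h$ with translates $h_n$, set
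$$(\nabla h)_b=X_b\sum_nh_n,\qquad m_b=X_b\sum_nn\,e_n .$$
Thus $m_{il}=-y^iy^l$ if $i$ and $l$ are in different cells, and $m_{il}=0$ otherwise. Let $\CE_T$ be the closure of the $\nabla h$, for $h$ smooth and compactly supported in finitely many cells. By truncation and mollification, it contains $\nabla h$ for every local $h\in L^2$ with all $X_bh\in L^2$.

We call $\alpha$ {\it closed} if $(\alpha,c)=0$ for every finite family $c$ of smooth compactly supported local functions with $\sum_bX_bc_b=0$. The following statement is proved in the Appendix.

\begin{pro}\label{closed}
The closed elements of $\CH_T$ are those of $\CE_T+\R m$.
\end{pro}

The family $c^0_{il}=z^iz^l$, with $i$ in cell $0$ and $l$ in cell $1$, satisfies $\sum_bX_bc^0_b=D(W_1-W_0)$. Therefore
\begin{equation}\label{c0}
c^0\perp\CE_T,\qquad (m,c^0)=-D^2T^2 .
\end{equation}
Define $(\CA\alpha)_b$ as follows: subtract from $\alpha_b$ its mean on each orbit of $X_b$, take the primitive of mean zero along the orbit, and multiply by $a_b$. The operator $\CA$ is antisymmetric, and it is bounded uniformly in $T$ because the periods are bounded. By the Lax--Milgram lemma there are unique $\chi^\pm_T\in m+\CE_T$ such that $(\gamma\pm\CA)\chi^\pm_T\perp\CE_T$. We set
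\begin{equation}\label{sigma}
\sigma(T)=\big(\chi^-_T,(\gamma+\CA)\chi^+_T\big)=\big(m,(\gamma\pm\CA)\chi^\pm_T\big)=\gamma\|\chi^\pm_T\|^2,\qquad \kappa(T)=\sigma(T)/T^2 .
\end{equation}

\begin{pro}\label{kappa}
The function $\kappa$ is continuous, and bounded above and below by positive constants. For bounded local $c$, the scalar product $(\chi^+_T,c)$ is continuous in $T$.
\end{pro}

\proof The bounds follow from $\|\chi^+_T\|\lesssim\|m\|\lesssim T$, from $\|c^0\|\lesssim T$ and from (\ref{c0}). Let $T_k\to T$. Along a subsequence, the scalar products of $\chi^+_{T_k}$ with local families of polynomial growth converge to those of some $\chi\in\CH_T$. This $\chi$ is closed, satisfies $(\chi,c^0)=-D^2T^2$, and is orthogonal to every $(\gamma-\CA)\nabla h$. By Proposition \ref{closed}, $\chi=\chi^+_T$. We conclude with $\sigma=((\gamma-\CA)m,\chi^+_T)$. \qed

\section{The large deviation functional}\label{s:functional}

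\subsection{Decomposition under time reversal}

Call a law $\MM$ {\it admissible} if it has a positive density in $L^2(\PP)$. With $\Ent$ the relative entropy,
\begin{equation}\label{var}
\log\EE_\PP\,e^{\lambda Q_t}=\sup_{\MM\ \rm admissible}\Lambda(\MM),\qquad \Lambda(\MM)=\lambda\,\EE Q_t-\Ent(\MM|\PP).
\end{equation}
From now on $\EE$ is the expectation under $\MM$. We write $f(\tau,z)$ for the Lebesgue density of $z_\tau$ and $h_\tau$ for its entropy relative to $\rho_{T_R}$. The bracket $\av{\cdot}$ is the average with respect to $t^{-1}f\,d\tau\,dz$. Finally $\tl=\lambda+\Delta/2$.

\begin{pro}\label{dec}
There are functions $v_b,w_b$ of $(\tau,z)$ such that, in the sense of distributions,
\begin{equation}\label{vw}
X_bf=(2v_b-\pi_b)f,\qquad \partial_\tau f+\sum_bX_b\big((a_b+2\gamma w_b)f\big)=0 .
\end{equation}
Moreover $\beta_L\EE Q_t=2\gamma t\sum_{b\ \rm left}\av{w_b\pi_b}$, the analogous formula holds for $-\beta_R\EE Q'_t$, and
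\begin{equation}\label{sym}
\Lambda(\MM)\le\tl\,\EE Q_t-t\,\CC-\tfrac12(h_0+h_t),\qquad \CC=\gamma\sum_b\av{v_b^2+w_b^2}.
\end{equation}
If $\MM$ is obtained by adding bounded drifts $2\gamma u_b(z)$ to the $\omega_b$, then $v_b+w_b=u_b$.
\end{pro}

The two parts of the cost $\CC$ correspond to the entropy production and to the functional $K$ of \cite{BL}. We use forward and backward drifts as in \cite{Fo}.

\medskip
\proof By Girsanov's theorem, $\omega_b$ has under $\MM$ a drift $a_b-\gamma\pi_b+2\gamma u_b$. After time reversal it has a drift $-a_b-\gamma\pi_b+2\gamma\hat u_b$. Furthermore
$$\Ent(\MM|\PP)=h_0+\gamma\,\EE\int_0^t|u|^2,\qquad \Ent(\MM|\hat\PP)=h_t+\gamma\,\EE\int_0^t|\hat u|^2 .$$
By (\ref{GC}), the second entropy exceeds the first by $\Delta\EE Q_t$. Let $v$ and $w$ be the conditional expectations of $(u+\hat u)/2$ and $(u-\hat u)/2$ given $z_\tau$. Jensen's inequality gives (\ref{sym}).

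For a smooth $g$, the forward It\^o integral of $g\,d\omega_b$ has mean $\EE\int g(a_b-\gamma\pi_b+2\gamma u_b)$, and the backward one has mean $\EE\int g(a_b+\gamma\pi_b-2\gamma\hat u_b)$. The second integral minus the first is $2\gamma\int X_bg$, which gives the first equation in (\ref{vw}). Their half sum is the Stratonovich integral, whose mean is thus $t\av{g(a_b+2\gamma w_b)}$. This gives the remaining identities. \qed

The Hamiltonian term can be treated like $w$. For an edge $b$, let $\underline f$ be the minimum of $f$ on the orbit of $X_b$, and set $q_b=1-\underline f/f$. Since $\underline f$ is constant on orbits, $\av{X_bG}=\av{q_bX_bG}$. Since $fq_b^2\le4(\sqrt f-\sqrt{\underline f})^2$ and $X_b\sqrt f=v_b\sqrt f$, we have $\av{q_b^2}\lesssim\av{v_b^2}$. The {\it flow} $\iota_b=2\gamma w_b+a_bq_b$ therefore satisfies
\begin{equation}\label{cons}
\sum_b\av{\iota_b^2}\lesssim\CC,\qquad \Big|\sum_b\av{\iota_bX_bG}\Big|\le\frac{2\|G\|_\infty}t
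\end{equation}
for every bounded $C^1$ function $G(z)$ with derivatives of polynomial growth.

\subsection{Local inequalities}

Set $s_n=e_n+e_{n+1}$ and $\Gamma_n=e_n/e_{n+1}+e_{n+1}/e_n$. Let $I_n$ be the sum of $\av{v_b^2}$ over the edges contained in the cells $n,n+1$, so that $\sum_nI_n\lesssim\CC$. A function is {\it $n$-invariant} if it depends on these two cells only through $s_n$. Let $\Pi_n$ be the microcanonical average over the two cells.

On the surface $\{s_n=s\}$, the sum of the $|X_bg|^2$ is comparable to $s$ times the squared tangential gradient of $g$. This surface is uniformly bi-Lipschitz to a sphere of radius $\sqrt s$, and the measures are comparable. The Poincar\'e inequality on the sphere gives $\|\sqrt f-\Pi_n\sqrt f\|^2\lesssim I_n$ in $L^2(t^{-1}d\tau\,dz)$. The sets $\{z_n=0\}$ and $\{z_{n+1}=0\}$ have codimension at least $3$, so Hardy's inequality gives the same bound with the weight $\Gamma_n$. Splitting $\sqrt f$ into $\Pi_n\sqrt f$ and the rest, we obtain for $n$-invariant $h\ge0$
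\begin{equation}\label{loc}
\av{h\,\Gamma_n1_{\Gamma_n>K}}\lesssim\varepsilon_K\av h+\|h\|_\infty I_n,\qquad
\av{hs_n^2}\lesssim\av{he_ne_{n+1}}+\|hs_n^2\|_\infty I_n ,
\end{equation}
where $\varepsilon_K$ is bounded and tends to $0$ as $K\to\infty$. Let $f^{kl}$ be $f$ with the cells $k<l$ exchanged. Writing this exchange as a product of adjacent ones, we also get
\begin{equation}\label{swap}
\|f-f^{kl}\|_{L^1}^2\lesssim(l-k)\sum_{k\le n<l}I_n .
\end{equation}

The next estimate limits the concentration of energy. Test fields built from partial sums of the energy are used for the same purpose in \cite{BP}.

\begin{pro}\label{hardy}
Let $n_0<n_1$, $E_*\ge0$ and $E_n=E_*+e_n+\dots+e_{n_1}$. If $0\le\zeta_n\le1$ and $\zeta_{n_1}=0$, then
$$\sum_{n_0\le n<n_1}\av{\zeta_n^2s_n^2/E_n^2}\lesssim\sum_{n_0\le n<n_1}\big(I_n+(\zeta_{n+1}-\zeta_n)^2\big).$$
In particular $\av{H^{-2}\sum_ne_n^2}\lesssim\CC+1/N$.
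\end{pro}

\proof The function $\zeta_n^2/E_n$ is $n$-invariant. Multiply it by the translate $c^n$ of the family $c^0$, test the first equation of (\ref{vw}), and sum by parts in $n$. This gives
\begin{equation}\label{id}
\sum_n\av{\frac{\zeta_n^2W_{n+1}e_n}{E_nE_{n+1}}}+\sum_n\av{(\zeta_{n+1}^2-\zeta_n^2)\frac{W_{n+1}}{E_{n+1}}}+\av{\frac{\zeta_{n_0}^2W_{n_0}}{E_{n_0}}}
=\frac2D\sum_{n,b}\av{\frac{\zeta_n^2c^n_bv_b}{E_n}} .
\end{equation}
Let $A$ and $B$ be the two sides of the inequality to be proved. By (\ref{loc}), $A$ is bounded, up to a constant, by $B$ plus the first sum in (\ref{id}). The second sum and the right hand side are $\lesssim\sqrt{AB}+B$, and the third term is nonnegative. Hence $A\lesssim B$. For the last claim, take $E_*=0$, $n_0=1$, $n_1=N$ and $\zeta_n=1-n/N$, then add the mirror image of the estimate. \qed

\subsection{Entropy production near the thermostats}\label{s:entropy}

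We now write the entropy balance of the first $k$ cells. Such balances are classical for infinite systems \cite{Fr}, and the term at the cut is the information flow of \cite{HE}. Here the derivatives of the marginal density at the cut are not controlled by $\CC$. We therefore also observe the energy of the next cell, up to a random factor.

Let $Y$ be an independent variable with density $\varrho(y)\propto1/\cosh(3y)$, and let $\eta=\varrho'/\varrho$, which is bounded. The observation is
$$O=(z_1,\dots,z_k,\ell),\qquad\ell=\log e_{k+1}+Y .$$
Let $\bar f(\tau,\cdot)$ be its density. Set $S_k(\tau)=-\int\bar f\log\bar f$ and $\Psi_k(\tau,z)=E_Y\log\bar f(\tau,O)$. Write $\bar v_b,\bar w_b$ for the conditional expectations given $(\tau,O)$. An index $b$ is {\it inner} if it is a left thermostat or an edge contained in the first $k$ cells. It is a {\it cut edge} if it is an edge meeting cell $k+1$.

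Fix $\delta\in(0,1/8)$. We denote by $S_L$, $P_L$ and $\Phi_L$ the averages over $k\in[\delta N,2\delta N]$ of
$$S_k,\qquad4\gamma\sum_{b\ \rm inner}\av{\bar v_b\bar w_b},\qquad\sum_{b\ \rm cut}\av{\iota_bX_b\Psi_k}.$$
Their mirror images at the right end are denoted by $S_R$, $P_R$ and $-\Phi_R$. Let $\CC_\partial$ be the part of $\CC$ due to the thermostats and to the edges within $2\delta N$ cells of the ends. Clearly $|P_L|+|P_R|\le2\CC_\partial$.

\begin{pro}\label{balance}
We have $|\Phi_L|+|\Phi_R|\le C_\delta\big(\sqrt{\CC/N}+\CC/N\big)$ and
\begin{equation}\label{bal}
\begin{aligned}
\beta_L\EE Q_t&=S_L(t)-S_L(0)+t(\Phi_L+P_L),\\
\beta_R\EE Q'_t&=S_R(0)-S_R(t)+t(\Phi_R-P_R).
\end{aligned}
\end{equation}
Given $\beta_0>0$, let $h'_\tau$ be the entropy of $f(\tau,\cdot)$ relative to $\rho_{1/\beta_0}$. Then $S=S_L$ and $S=S_R$ satisfy
\begin{equation}\label{S}
-h'_\tau-C(N+h_\tau/N)\le S(\tau)\le\beta_0\EE H_\tau+C(N+h_\tau/N),\qquad C=C(\beta_0,\delta).
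\end{equation}
\end{pro}

\proof Under $\rho_{1/\beta_0}$, the density of $O$ is $\exp(-\beta_0\sum_{n\le k}e_n+O(N)+O(|\ell|))$. The entropy of $\bar f$ relative to it lies between $0$ and $h'_\tau$. By the entropy inequality, the average over $k$ of $\EE|\ell|$ is $\lesssim1+h_\tau/N$. This proves (\ref{S}).

\step{Derivatives of $\bar f$.} Let $b$ be inner and let $i$ be a coordinate of cell $k$. We have
\begin{equation}\label{der}
\begin{aligned}
X_b\log\bar f&=2\bar v_b-\pi_b,\qquad\qquad\partial_\ell\log\bar f=\EE[\eta(Y)\,|\,\tau,O],\\
\partial_i\log\bar f&=\EE\Big[\sum_{l\in k+1}\frac{2z^lv_{il}}{W_{k+1}}+y^i\Big(\frac{\eta(Y)}{e_{k+1}}-\dv Z_{k+1}\Big)\,\Big|\,\tau,O\Big].
\end{aligned}
\end{equation}
The first two formulas are immediate. For the third, note that $\partial_i-y^iZ_{k+1}$ acts on functions of $O$ as $\partial_i-(y^i/e_{k+1})\partial_\ell$, and integrate by parts using (\ref{Z}) and (\ref{vw}).

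An edge $(i,l)$ between cells $k$ and $k+1$ acts on functions of $O$ as $y^l\partial_i-(y^iy^l/e_{k+1})\partial_\ell$. An edge between cells $k+1$ and $k+2$ acts as $(y^iy^l/e_{k+1})\partial_\ell$. An edge inside cell $k+1$ acts trivially. For $l$ in cell $k+1$ we have $|y^l|\lesssim e^{-Y/2}e^{\ell/2}$, and $e^{\ell/2}$ can be moved inside the conditional expectation. The Cauchy--Schwarz inequality in $Y$ gives, for cut edges,
\begin{equation}\label{cut}
|X_b\Psi_k|^2\lesssim E_Y\,\EE\Big[e^Y\Big(\Gamma_k+\sum_{b'\in B_k}v_{b'}^2\Big)\,\Big|\,\tau,O\Big]+\Gamma_k+\Gamma_{k+1}.
\end{equation}
By (\ref{loc}), $\av{|X_b\Psi_k|^2}\lesssim1+I_k+I_{k+1}$. The bound on $\Phi_L$ follows after averaging over $k$.

\step{The balance.} Projecting (\ref{vw}) yields an equation $\partial_\tau\bar f+\sum_VV(c_V\bar f)=0$. Here $V$ runs over the smooth divergence free fields appearing in (\ref{der}), and $c_V$ is the conditional expectation of the corresponding velocity. For $V\ne\partial_\ell$, both $c_V$ and $V\log\bar f$ are locally in $L^2(\bar f)$. For $V=\partial_\ell$, the first is in $L^1(\bar f)$ and the second is bounded. By the estimates above, their products are in $L^1(\bar f)$. We claim that
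$$S_k(t)-S_k(0)=-t\sum_V\av{c_V\,V\log\bar f}.$$
This is the renormalization argument of \cite{DL}. Mollify the equation and multiply it by a bounded truncation of the logarithm of the mollified density, and by cutoffs in $\sum_{n\le k}e_n$ and in $\ell$. The commutators vanish in $L^1_{\rm loc}$ by Friedrichs' lemma. The quadratic terms are uniformly integrable by Jensen's inequality, so they converge. The cutoffs and the truncation are then removed by dominated convergence, the entropies at times $0$ and $t$ being finite.

The inner Hamiltonian terms contribute $\int X_b\bar f=0$. By (\ref{der}) and Proposition \ref{dec}, the inner terms in $w$ contribute $\beta_L\EE Q_t-4\gamma t\sum\av{\bar v_b\bar w_b}$. A cut edge contributes $-t\av{(a_b+2\gamma w_b)X_b\Psi_k}=-t\av{\iota_bX_b\Psi_k}$, where the last identity is obtained first for the truncated logarithm. This proves (\ref{bal}). \qed

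\begin{pro}\label{apriori}
Let $\tl=\lambda_L+\lambda_R$, where $\lambda_L\lambda_R\ge0$, $|\lambda_L|<\beta_L/2$ and $|\lambda_R|<\beta_R/2$. There are constants $c,C>0$ such that, for $N$ large and $t\ge N^2$,
\begin{align}
\Lambda(\MM)&\le t\Big(\frac{\lambda_L}{\beta_L}\Phi_L+\frac{\lambda_R}{\beta_R}\Phi_R-(\CC-\CC_\partial)\Big)+CN,\label{sharp}\\
\Lambda(\MM)&\le Ct/N-c\,(t\,\CC+h_0+h_t).\label{rough}
\end{align}
\end{pro}

Such a splitting of $\tl$ exists exactly when $-\beta_R<\lambda<\beta_L$.

\medskip
\proof Write $\tl Q_t=\lambda_LQ_t+\lambda_RQ'_t+\lambda_R(H_t-H_0)$ in (\ref{sym}) and insert (\ref{bal}). Let $\vartheta<1/2$ be the larger of $|\lambda_L|/\beta_L$ and $|\lambda_R|/\beta_R$. The terms $P_L,P_R$ contribute at most $2\vartheta t\,\CC_\partial$. At each of the times $\tau=0,t$, the entropies $S_L$ and $S_R$ appear with opposite signs. By (\ref{S}), the terms at time $\tau$ are at most
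$$\vartheta h'_\tau+(\beta_0+|\lambda_R|)\,\EE H_\tau-\tfrac12h_\tau+C(N+h_\tau/N).$$
Since $h_\tau=h'_\tau+(\beta_R-\beta_0)\EE H_\tau+O(N)$, this is at most $CN-ch_\tau$ when $\beta_0$ is small. This gives (\ref{sharp}), with the additional terms $-(1-2\vartheta)t\,\CC_\partial-c(h_0+h_t)$. The bound on $\Phi_L,\Phi_R$ then gives (\ref{rough}). \qed

\section{States of small cost}\label{s:limit}

In this section we consider a sequence of admissible laws with $t/N^2\to\infty$ and $\CC\lesssim1/N$. We pass to subsequences without further mention. Convergence in law or in probability refers to $\av\cdot$.

\subsection{Local equilibrium}

\begin{pro}\label{LE}
There is a random measurable profile $T:[0,1]\to(0,\infty)$ such that, jointly in law,
$$\frac1N\sum_n\varphi(n/N)\,g_n\longrightarrow\int_0^1\varphi(x)\,E_{T(x)}g\,dx$$
for continuous $\varphi$, and for $g$ either local, bounded and continuous, or equal to $e$. The law of $(z_1,z_2)$ converges to $\rho_{T_L}$, and that of $(z_{N-1},z_N)$ to $\rho_{T_R}$.
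\end{pro}

\proof The law of $(z_1,z_2)$ is asymptotically invariant under $\Pi_1$. By the Gaussian Poincar\'e inequality, a thermostated coordinate is asymptotically Maxwellian at temperature $T_L$ and independent of the other coordinates. These two properties imply tightness and characterize $\rho_{T_L}$. Next take $g=\min(1,|\log e|/K)$. Exchanging the cells $n,n+1$ and using $\av{\Gamma_n}\lesssim1$, we get $|\av{g_{n+1}-g_n}|\lesssim\sqrt{I_n}/K$. Since $\sum_n\sqrt{I_n}\lesssim1$, the variables $\log e_n$ are tight, uniformly in $n$.

The empirical distribution of $n/N$ and of the configuration seen from $n$ therefore converges in law to a random measure $dx\,\mu_x$. Let $g$ be a product of bounded functions of single cells. On a window of $\varepsilon N$ cells, compare the average of $g$ with the product of the averages of its factors. Expand the mean square of the difference. By (\ref{swap}), all the terms with distinct indices agree up to $O(\sqrt\varepsilon)$. Hence the mean square is $O(\sqrt\varepsilon)+o(1)$, and $\mu_x$ is a homogeneous product measure for a.e.\ $x$.

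The mean square of a weighted average of the translates of $g-\Pi_0g$ also tends to $0$. Indeed $\|f-\Pi_nf\|_{L^1}\to0$, and such an average is $n$-invariant up to $O(1/N)$. Thus $\mu_x$ is invariant under $\Pi_0$. Its one-cell marginal has no atom at $0$, so it has a density $h(e)$ such that $h(e)h(e')$ depends only on $e+e'$. This means that $\mu_x$ is a Gibbs measure.

Finally, $NH^{-2}\sum e_n^2$ is tight by Proposition \ref{hardy}. If this variable is at most $K$, a fraction $1/4K$ of the cells have energy at least $H/2N$. Hence $H/N$ is tight, and so is $N^{-1}\sum e_n^2$. This allows $g=e$. \qed

\subsection{The constitutive relation}

Let $\bE$ be the expectation over the profile $T(\cdot)$. Let $\mathbb L$ be the Hilbert space of families depending on $T(\cdot)$ and $x$, with values in $\CH_{T(x)}$ and squared norm $\bE\int_0^1\|\cdot\|^2dx$.

A {\it test field} is a family $c^N_b=G\,\varphi(n/N)\,c_b(z)$, $b\in B_n$. Here $\varphi\in C_c^\infty(0,1)$. The family $c$ is covariant, local and a.e.\ continuous, and $c_b^2$ grows at most linearly with the energy. The factor $G$ is a smooth compactly supported function of $H/N$ and of finitely many smooth averages $N^{-1}\sum\varphi_i(n/N)e_n$. Note that
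\begin{equation}\label{G}
|X_bG|\lesssim s_n/N^2\ \ (b\in B_n),\qquad|X_bG|\lesssim|\pi_b|/N\ \ (b\text{ a thermostat}),\qquad\av{1_{H\le KN}\textstyle\sum_ne_n^2}\lesssim N .
\end{equation}
By Proposition \ref{LE} and the last bound, the scalar products $N^{-1}\sum_b\av{c_b^N\tilde c_b^N}$ of test fields converge to the scalar products of their limits in $\mathbb L$. These limits span a dense subspace.

The fields $Nv$, $Nw$, $Nq$, $N\iota$ are bounded for this scalar product. They therefore have weak limits in $\mathbb L$, which we denote again by $v,w,q,\iota$. For instance $\sum_b\av{v_bc^N_b}\to\bE\int(v,c)\,dx$. The norms are lower semicontinuous on each subinterval of $[0,1]$. The convergence extends to the fields $c^N$ which can be approximated in norm by sums of test fields, uniformly for large $N$. We say that such fields {\it converge strongly}. We define the macroscopic current by $j=(\iota,m)$. It satisfies $\bE\int j^2/T^2<\infty$.

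\begin{pro}\label{const}
Almost surely $\log T\in H^1$, $T(0)=T_L$ and $T(1)=T_R$, and $\bE\int(\log T)'^2<\infty$. With $\beta=1/T$, we have a.e.
\begin{equation}\label{CR}
v\in-\tfrac12\beta'm+\CE_T,\qquad\iota\perp\CE_T,\qquad2\gamma\,(v\pm w,\chi^\pm_T)=\pm j-\sigma\beta' .
\end{equation}
Consequently $\gamma(\|v\|^2+\|w\|^2)\ge j^2/4\sigma+\sigma\beta'^2/4$. Moreover
\begin{equation}\label{flux}
N\Phi_L\to\frac1\delta\,\bE\int_\delta^{2\delta}\beta j\,dx,\qquad N\Phi_R\to\frac1\delta\,\bE\int_{1-2\delta}^{1-\delta}\beta j\,dx .
\end{equation}
\end{pro}

\proof

\step{The field $v$.} Test the first equation of (\ref{vw}) with a test field built from a finite family $c$ such that $\sum X_bc_b=0$. By (\ref{G}) the derivative of $G$ is negligible, so $v$ is closed. By Proposition \ref{closed} and (\ref{c0}), $v\in\mathsf sm+\CE_T$ with $|\mathsf s|\lesssim\|v\|/T$.

Let $g$ be a smooth, bounded, strictly increasing function of $e$, and let $\hat g=E_Tg$. On each surface $\{e_0+e_1=s\}$ solve $\sum_bX_b^2\phi=g_1-g_0$, the sum being over the edges of the two cells, and set $c_b=X_b\phi$. After a dilation by $\sqrt s$, this equation is uniformly elliptic with uniformly Lipschitz coefficients. Hence $c$ is bounded, and it is smooth away from the origin. We have $c\perp\CE_T$ and $(m,c)=d\hat g/d\beta$. Testing with $c$ and summing by parts gives
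$$\partial_x\,\hat g(T(x))=-2(v,c)=-2\mathsf s\;d\hat g/d\beta$$
in the sense of distributions. So $\hat g(T)$ has a continuous version, and $\beta'=-2\mathsf s$ wherever $0<T<\infty$. There $|(\log T)'|\lesssim\|v\|$, so $T$ cannot reach $0$ or $\infty$. By (\ref{swap}), the law of two distinct cells among the first $\varepsilon N$ is within $O(\sqrt\varepsilon)$ of that of $(z_1,z_2)$. This gives $T(0)=T_L$, and the right end is the same.

\step{The flow.} Apply (\ref{cons}) to $G\sum_n\varphi(n/N)h_n$, with $h$ smooth, local and compactly supported. This function is $O(N)$. By (\ref{G}), the terms in which $G$ is differentiated tend to $0$. Hence $\iota\perp\CE_T$.

Computing $\av{X_b(Gg)}$ first with $q_b$ and then with $v_b$, we find in the limit $E_T\,q_bX_bg=-2E_T\,v_bg$. This extends to all $g\in L^2$ with $X_bg\in L^2$. The components of an element $\alpha$ of $m+\CE_T$ have mean zero on orbits. Therefore $(\iota,\alpha)=2\gamma(w,\alpha)-2(v,\CA\alpha)$, and
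$$2\gamma(v\pm w,\chi^\pm)=\pm(\iota,\chi^\pm)+2\big(v,(\gamma\pm\CA)\chi^\pm\big)=\pm j-\sigma\beta'$$
by (\ref{sigma}). The bound on the cost follows from the Cauchy--Schwarz inequality.

\step{The entropy flux.} Let $g$ be a bounded continuous function of one cell. By (\ref{swap}), the conditional expectations of $g_{k+1}$ and of $l^{-1}(g_{k+1}+\dots+g_{k+l})$ given $(\tau,z_1,\dots,z_k)$ differ by $o(1)$ in $L^1$. Take $k$ uniform in $[\delta N,2\delta N]$, and let $N$ and then $l$ tend to infinity. By Proposition \ref{LE}, this average is close in probability to $E_Tg$, where $T$ is the local temperature read from the cells $k-l,\dots,k$. So the conditional law of $z_{k+1}$ converges weakly to $\rho_T$, in probability.

In (\ref{der}), the contribution of $v$ to $X_b\Psi_k$ vanishes in mean square by (\ref{cut}). For fixed $\ell$, the other terms are ratios of integrals of bounded continuous functions against this conditional law, with a positive denominator. They thus converge in probability to their values under $\rho_T$. Their contributions to $X_b\Psi_k$ have uniformly integrable squares, by (\ref{cut}) and (\ref{loc}).

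Under $\rho_T$ one has $\Psi_k=-\beta\sum_{n\le k}e_n+\psi_T(e_{k+1})+{\rm const}$, where $|\psi_T'(e)|\lesssim1/e$. Summing over $k$, the cut derivatives therefore converge strongly to $\beta m+\nabla\psi_T$ on $[\delta,2\delta]$. Since $\nabla\psi_T\in\CE_T$, this gives (\ref{flux}). \qed

\subsection{Conservation of energy}

We say that a $C^1$ function $\theta(x,T)$ on $[0,1]\times(0,\infty)$ is a {\it potential} if it vanishes for large $T$ and does not depend on $T$ for small $T$. We write $\theta'$ for the derivative of $x\mapsto\theta(x,T(x))$.

\begin{pro}\label{CL}
As $\delta\to0$, the two limits in (\ref{flux}) converge. Denote their limits by $\beta_LJ_L$ and $\beta_RJ_R$. For every potential,
\begin{equation}\label{cl}
\bE\int_0^1j\,\theta'\,dx=\theta(1,T_R)\,J_R-\theta(0,T_L)\,J_L .
\end{equation}
\end{pro}

We do not claim that $J_L=J_R$, since a bounded test function does not see energy stored at very high temperature.

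\medskip
\proof

\step{High energies.} In Proposition \ref{hardy} take $E_*=\varepsilon N$ and $\zeta_n=\zeta(n/N)$, with $\zeta$ smooth and compactly supported in a fixed interval $(n_0/N,n_1/N)$. Let $\mathsf I$ be the limit of $N\sum_{n_0\le n<n_1}I_n$. We claim that, with a constant independent of $\varepsilon$ and $\zeta$,
\begin{equation}\label{defect}
\lim_{K\to\infty}\limsup_NN\sum_n\av{\zeta_n^2\,\frac{e_ne_{n+1}}{E_{n+1}^2}\,1_{s_n>K}}\lesssim\mathsf I .
\end{equation}
Let $\mathsf d$ be the same limit with $s_n^2/E_n^2$ in place of $e_ne_{n+1}/E_{n+1}^2$. It is finite by Proposition \ref{hardy}. Multiply (\ref{id}) by $N$, and split the first and last sums according to whether $s_n\le K$. Let $\mathsf E(x)$ be the limit of $E_n/N$. As $N\to\infty$ and then $K\to\infty$, the parts with $s_n\le K$ converge to $D\,\bE\int\zeta^2T\bar e(T)/\mathsf E^2$ and to $-D\,\bE\int\zeta^2T'/\mathsf E$. For the latter we use (\ref{CR}) and (\ref{c0}). The second sum is uniformly integrable by Proposition \ref{hardy}, and it converges to $D\,\bE\int(\zeta^2)'T/\mathsf E$. Since $\mathsf E'=-\bar e(T)$, these three limits cancel by an integration by parts.

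The remaining part of the first sum is thus asymptotically equal to the remaining part of the last one, which is $\lesssim\sqrt{\mathsf I\mathsf d}$. By (\ref{loc}), $\mathsf d\lesssim\sqrt{\mathsf I\mathsf d}+\mathsf I$, so $\mathsf d\lesssim\mathsf I$. Finally $e_ne_{n+1}/E_{n+1}^2\lesssim\Gamma_ns_n^2/E_n^2$, as one sees by distinguishing whether $e_n\le E_{n+1}$. The first inequality of (\ref{loc}) now gives (\ref{defect}). The mirror image of (\ref{defect}) holds as well.

\step{Potentials vanishing near $x=0,1$.} We regard $\theta$ as a function of $x$ and of the energy density $\bar e(T)$. Let $\Theta(x,\mathsf e)=-\int_{\mathsf e}^\infty\theta(x,\cdot)$, which is bounded. For $l=\lfloor\varepsilon N\rfloor$, let $e_n^l$ be the mean energy of the cells $n+1,\dots,n+l$. The function $\mathcal G=\sum_n\Theta(n/N,e_n^l)$ is $O(N)$. For small $\varepsilon$ it does not depend on the end cells, and for $b\in B_n$
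$$X_b\mathcal G=\psi_n^\varepsilon m_b,\qquad\psi_n^\varepsilon=\frac1l\Big[\theta\Big(\frac nN,e_n^l\Big)-\theta\Big(\frac{n-l}N,e_{n-l}^l\Big)\Big].$$
Since $t\gg N^2$, (\ref{cons}) gives $N\sum_n\sum_{b\in B_n}\av{\iota_b\psi^\varepsilon_nm_b}\to0$. The same holds for the average $\bar\psi_n$ of the $\psi_n^{\varepsilon'}$ over the $M$ scales $\varepsilon'=2^{-1}\varepsilon,\dots,2^{-M}\varepsilon$.

Let $l_*$ be the smallest of these $M$ lengths. Let $E^+$ and $E^-$ be the energies of the $l_*$ cells to the right and to the left of the bond $(n,n+1)$. The first term of $\psi^{\varepsilon'}_n$ vanishes unless $E^+\lesssim l$, and the second unless $E^-\lesssim l$. Summing a geometric series,
$$|\bar\psi_n|\lesssim\frac1M\Big(\frac1{l_*+E^+}+\frac1{l_*+E^-}\Big).$$
Cover the support by intervals of length of order $l_*$, with bounded overlap, and apply (\ref{defect}). Since $m_b^2\lesssim e_ne_{n+1}$, the terms with $s_n>K$ contribute $O(1/M)$ as $N$ and then $K$ diverge. The field $N\bar\psi_nm_b1_{s_n\le K}$ converges strongly. Denoting by $\psi^\varepsilon(x)$ and $\bar\psi(x)$ the limits of $N\psi^\varepsilon_n$ and $N\bar\psi_n$, we conclude that
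\begin{equation}\label{1M}
\Big|\bE\int j\,\bar\psi\,dx\Big|\lesssim\frac1M\qquad\text{uniformly in }\varepsilon .
\end{equation}

For each profile, $\psi^\varepsilon\to\theta'$ in $L^2(dx)$ as $\varepsilon\to0$. We also claim that $\int(T\psi^\varepsilon)^2\lesssim1+\int(\log T)'^2$. Take an interval $A$ of length $\varepsilon$, and let $\mathsf F$ be the integral of $(\log T)'^2$ over its $\varepsilon$-neighbourhood.
\begin{itemize}
\item If $\varepsilon\mathsf F\le1$, then $T$ varies by a bounded factor there. Where $\psi^\varepsilon\ne0$ we have $T\lesssim1$ and $|\psi^\varepsilon|^2\lesssim1+\mathsf F/\varepsilon$.
\item If $\varepsilon\mathsf F>1$ and $\psi^\varepsilon(x)\ne0$, then $\int T\lesssim\varepsilon$ on one of the two intervals of length $\varepsilon$ adjacent to $x$. As $T\gtrsim T(x)$ within distance $1/\mathsf F$ of $x$, we get $T(x)\lesssim\varepsilon\mathsf F$. The integral of $T$ over the set of such $x\in A$ is $\lesssim\varepsilon$, and $|\psi^\varepsilon|\lesssim1/\varepsilon$.
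\end{itemize}
In both cases $\int_A(T\psi^\varepsilon)^2\lesssim\varepsilon+\mathsf F$, which proves the claim. Thus $T\psi^\varepsilon\to T\theta'$ weakly in $L^2(\bE\otimes dx)$. Letting $\varepsilon\to0$ and then $M\to\infty$ in (\ref{1M}) gives $\bE\int j\theta'=0$.

\step{General potentials.} Apply this to $\zeta\theta$, where $\zeta$ is a limit of smooth cutoffs, rising linearly from $0$ to $1$ on $[\delta,2\delta]$ and decreasing symmetrically at the other end. The function $T\theta$ is Lipschitz in $(x,\log T)$. Hence $|\theta-\theta(0,T_L)\beta/\beta_L|\lesssim\beta\,(x+|\log(T/T_L)|)$. Replacing $\theta$ by $\theta(0,T_L)\beta/\beta_L$ in $\delta^{-1}\bE\int_\delta^{2\delta}j\theta$ therefore produces an error of at most
$$C\Big(\bE\int_0^{2\delta}\beta^2j^2\Big)^{1/2}\Big(\delta+\bE\int_0^{2\delta}(\log T)'^2\Big)^{1/2},$$
which tends to $0$ with $\delta$. The right end is the same. Potentials supported near one end show that $J_L$ and $J_R$ exist, and (\ref{cl}) follows. \qed

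\section{Large deviations of the current}\label{s:current}

\begin{theorem}\label{main}
Assume (\ref{U}), and let $\gamma>0$ and $T_L\ge T_R>0$. Let $\kappa$ be given by (\ref{sigma}) and $\CF$ by (\ref{F}). For every $\lambda\in(-\beta_R,\beta_L)$ and every sequence $t=t_N$ with $t/N^2\to\infty$,
$$\lim_{N\to\infty}\frac Nt\log\EE_\PP\,e^{\lambda Q_t}=\CF(\lambda)<\infty .$$
\end{theorem}

We make a few comments before the proof. Since $t_N$ is arbitrary, the theorem contains the limit in which $t$ diverges before $N$, for both the upper and the lower limit in $t$.

Expanding the square in (\ref{F}) gives
\begin{equation}\label{Fsym}
\CF(\lambda)=\sup_{J,\,T(\cdot)}\Big\{\tl J-\int_0^1\Big(\frac{J^2}{4\sigma}+\frac{\sigma\beta'^2}4\Big)dx\Big\}.
\end{equation}
So $\CF$ is convex, even in $\tl$, and zero at $\tl=\pm\Delta/2$. For $0<|\tl|<\Delta/2$ the proof yields the parametric form of \cite{BD},
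\begin{equation}\label{param}
|\tl|=\frac12\int_{T_R}^{T_L}\frac{dT}{T^2\sqrt{1+A\sigma}},\qquad\CF=-\frac A4\Big(\int_{T_R}^{T_L}\frac{\kappa\,dT}{\sqrt{1+A\sigma}}\Big)^2,\qquad A>0 .
\end{equation}

The theorem implies Fourier's law. Since $\CF$ is finite near $0$, almost optimal pairs in (\ref{F}) have bounded $J$ and vanishing cost as $\lambda\to0$. Then $\log T$ is bounded in $H^1$ and $J+\kappa T'\to0$ in $L^2$. Hence $\CF$ is differentiable at $0$, and
$$\frac{NQ_t}t\longrightarrow\CF'(0)=\int_{T_R}^{T_L}\kappa(T)\,dT$$
in probability and in expectation. More generally, if $\CF$ is differentiable at $\lambda$ and $J=\CF'(\lambda)$, the G\"artner--Ellis argument shows that the event $NQ_t/t\simeq J$ has rate $\lambda J-\CF(\lambda)$ at speed $t/N$.

\medskip
\noindent{\it Proof of Theorem \ref{main}.}

\step{The upper bound.} Choose almost optimal laws in (\ref{var}). Along a subsequence on which $N\Lambda/t$ is bounded below, (\ref{rough}) gives $\CC\lesssim1/N$, so section \ref{s:limit} applies. Let $N\to\infty$ and then $\delta\to0$ in (\ref{sharp}). By Propositions \ref{const} and \ref{CL},
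\begin{equation}\label{macro}
\limsup\frac Nt\Lambda\le\lambda_LJ_L+\lambda_RJ_R-\bE\int_0^1\Big(\frac{j^2}{4\sigma}+\frac{\sigma\beta'^2}4\Big)dx
\end{equation}
for every splitting allowed in Proposition \ref{apriori}. We bound the right hand side by $\CF(\lambda)$ with a suitable potential in (\ref{cl}). We treat $\tl\ge0$; for $\tl<0$ one changes the sign of the potential.

\medskip
{\it The case $\tl\ge\Delta/2$.} Here $\CF(\lambda)\ge0$. Let $\mu>\CF(\lambda)$. On the half plane $\{(x,\beta):\beta>0\}$, consider the Jacobi metric
$$ds^2=\frac\mu\sigma\,dx^2+\frac14\,d\beta^2 .$$
We claim that the points $\mathsf L=(0,\beta_L)$ and $\mathsf R=(1,\beta_R)$ are at distance at least $\tl$.

Suppose that their distance $\mathsf l$ is smaller. Since $\tl<(\beta_L+\beta_R)/2$, curves of length less than $\tl$ between them stay in a compact set. So there is a shortest curve. Varying its first coordinate shows that $\sigma^{-1}dx/ds$ is constant, and we call this constant $2/J$. The curve is then the graph of a Lipschitz profile, with $ds/dx=J/2\sigma$. This means that $J^2/4\sigma=\mu+\sigma\beta'^2/4$. The value of this pair in (\ref{Fsym}) is $\mu+J(\tl-\mathsf l)>\mu$, a contradiction.

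Take any allowed splitting and set
$$\theta=\big(\lambda_R-\operatorname{dist}(\mathsf R,\cdot)\big)_+-\big(\lambda_L-\operatorname{dist}(\mathsf L,\cdot)\big)_+ .$$
The two open balls are disjoint, so $\theta$ is $1$-Lipschitz, with $\theta(\mathsf L)=-\lambda_L$ and $\theta(\mathsf R)=\lambda_R$. It has compact support because $\lambda_L<\beta_L/2$ and $\lambda_R<\beta_R/2$. Since the metric is continuous, the mollifications of $\theta$ are potentials with Lipschitz constant $1+o(1)$. By (\ref{cl}),
$$\lambda_LJ_L+\lambda_RJ_R\le\bE\int|j|\Big(\frac\mu\sigma+\frac{\beta'^2}4\Big)^{1/2}\le\mu+\bE\int\Big(\frac{j^2}{4\sigma}+\frac{\sigma\beta'^2}4\Big).$$
Thus (\ref{macro}) is at most $\mu$.

\medskip
{\it The case $0<\tl<\Delta/2$.} Let $A$ be given by the first equation of (\ref{param}). Set $g=(1+A\sigma)^{-1/2}$ on $[\beta_L,\beta_R]$ and $g=0$ elsewhere. Take $\lambda_L=0$ and $\lambda_R=\tl$. Apply (\ref{cl}) to $C^1$ approximations of $\theta(\beta)=\frac12\int_0^\beta g$, and use $jg\beta'/2\le j^2/4\sigma+\sigma g^2\beta'^2/4$. This shows that (\ref{macro}) is at most
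$$-\frac14\,\bE\int\sigma(1-g^2)\beta'^2\,dx\le-\frac14\Big(\int_{\beta_L}^{\beta_R}\sqrt{\sigma(1-g^2)}\,d\beta\Big)^2=-\frac{AJ^2}4,\qquad J=\int_{\beta_L}^{\beta_R}\sigma g\,d\beta .$$
The same inequalities bound (\ref{Fsym}), and they are equalities for this $J$ and the profile $\beta'=J/(\sigma g)$. So $\CF(\lambda)=-AJ^2/4$, which proves the upper bound and (\ref{param}). For $\tl=0$ take $g=0$, $J=0$ and the profile with $\sqrt\sigma\beta'$ constant.

\step{The lower bound.} By continuity of $\kappa$, it suffices to consider in (\ref{F}) a number $J$ and a smooth profile $T^*$. Set $\mathsf u=J+\kappa(T^*)T^{*\prime}$ and $\varpi(x,T)=\int_{T^*(x)}^T\kappa$. Fix a small $r>0$. The temperatures with $|\varpi|\le r$ lie in a compact set $\mathcal K\subset(0,\infty)$.

For each $\varepsilon>0$ there is a bounded continuous local family $c$ such that
$$\sup_{T\in\mathcal K}\|c-\chi^+_T/2\sigma\|_{\CH_T}\le\varepsilon,\qquad\sup_{T>0}\|c\|_{\CH_T}\le C_r .$$
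Indeed, by Proposition \ref{kappa}, a bounded local approximation at one temperature remains valid at nearby temperatures. Finitely many of them are glued by a partition of unity, evaluated at the mean energy of a long block.

Let $\MM$ be obtained from $\PP$ by adding the drifts $2\gamma u_b$, with $u_b=N^{-1}\mathsf u(n/N)c_b$ for $b\in B_n$. We set $u_b=0$ on the thermostats and where $c_b$ does not fit in the chain. Then $h_0=0$ and $\Ent(\MM|\PP)=\gamma t\sum\av{u_b^2}\lesssim t/N$. By (\ref{rough}) with $\lambda=0$, we have $\CC\lesssim1/N$ and $h_t+\EE H_t\lesssim t/N$. So section \ref{s:limit} applies. Since $v+w=\mathsf uc$ in the limit, (\ref{CR}) gives
\begin{equation}\label{drive}
j=J-\varpi'+O_r(\varepsilon)\qquad\text{wherever }|\varpi|\le r .
\end{equation}

In (\ref{bal}) use $4\bar v\bar w\le(\bar v+\bar w)^2$, which gives $P_L,P_R\le C\delta/N$. Use also (\ref{S}) and $\EE Q'_t\le\EE Q_t+O(N)$. Letting $N\to\infty$ and then $\beta_0,\delta\to0$, we obtain
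\begin{equation}\label{sand}
J_R\le\liminf\frac Nt\EE Q_t\le\limsup\frac Nt\EE Q_t\le J_L .
\end{equation}
Let $\Upsilon$ be smooth, equal to $-1$ below $-r$ and to $0$ above $r$, with derivative $\dot\Upsilon>0$ in between. Then $\theta=\Upsilon(\varpi)$ is a potential with the same negative value at both ends. By (\ref{cl}) and (\ref{sand}), $\bE\int(j-J)\theta'\ge0$. With (\ref{drive}), this gives
$$\bE\int\dot\Upsilon(\varpi)\,\varpi'^2\,dx\le C_r\varepsilon^2 .$$
Since $\varpi$ vanishes at $x=0$, the probability that $\sup|\varpi|>r/2$ is $O_r(\varepsilon^2)$.

Next let $\Upsilon_0$ be smooth and supported in $(-r,r)$, with $\Upsilon_0(0)=1$. Applying (\ref{cl}) to $(x-1)\Upsilon_0(\varpi)$ and to $x\Upsilon_0(\varpi)$ gives $J_L=J+O_r(\varepsilon)$ and $J_R=J+O_r(\varepsilon)$. Finally,
$$\frac Nt\Ent(\MM|\PP)\to\gamma\,\bE\int\mathsf u^2\|c\|^2_{\CH_{T(x)}}dx\le\int_0^1\frac{\mathsf u^2}{4\sigma(T^*)}\,dx+o_r(1)+O_r(\varepsilon),$$
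where $o_r(1)$ tends to $0$ with $r$. Insert these estimates in (\ref{var}), and let $\varepsilon$ and then $r$ tend to $0$. The lower bound follows. Together with (\ref{rough}), it also shows that $\CF(\lambda)$ is finite. \qed

\section{Conclusion}

We have shown that the fluctuations of the heat current in a noisy anharmonic chain are determined by its conductivity through the additivity formula, at any distance from equilibrium. The proof never identifies the full dynamical large deviation functional. The entropy balance (\ref{bal}) accounts for the states of very high energy, and the single conservation law (\ref{cl}) suffices to show that time dependent profiles bring no gain.

We used the ellipticity of the noise on the energy surface of two adjacent cells, and the fact that the Hamiltonian vector field is a sum of fields which also carry noise. Both properties fail for velocity flips or momentum exchanges. Extending the result to such noises, to pinned chains, or to potentials of quartic growth would require further ideas.

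\section*{Appendix}

Here we prove Proposition \ref{closed}. The scheme, which is to localize a potential and identify the boundary terms, is Varadhan's \cite{V}. We replace the spectral gap by an isoperimetric inequality and a truncation. The temperature is fixed and $E=E_T$. The elements of $\CE_T+\R m$ are closed by integration by parts. Conversely, let $\alpha$ be closed.

\step{A potential.} Let $\Lambda=[-3n,3n]$, and let $\alpha^\Lambda$ be the conditional expectation of $\alpha$ given the cells of $\Lambda$. On the set where no $z_k$ vanishes, the $X_b$ with $b$ in $\Lambda$ span the tangent spaces of the surfaces $\{H_\Lambda={\rm const}\}$, by (\ref{Z}). By de Rham's theorem, $\alpha^\Lambda_b=X_bF$ on this set for some $F$. The complement has codimension $D$ in each surface and is removable. We normalize $F$ to have median zero on each surface.

Let $|\alpha_k|$ be the Euclidean norm of the $\alpha^\Lambda_b$ with $b$ in the cells $k,k+1$. The tangential gradient of $F$ is bounded by the norm of the vector $((\partial_i-y^iZ_0)F)_i$. By (\ref{Z}), this norm is at most a constant times
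$$\sum_k|\alpha_k|\big(e_k^{-1/2}+e_{k+1}^{-1/2}\big)+H_\Lambda^{1/2}\sum_k|\alpha_k|(e_ke_{k+1})^{-1/2}.$$
On the event $\Omega=\{H_\Lambda\le2\bar e\,|\Lambda|\}$, its expectation is $O(n^{3/2})$.

By (\ref{U}), the principal curvatures of $\{H_\Lambda=\mathsf h\}$ are $\gtrsim\mathsf h^{-1/2}$, so its Ricci curvature is $\gtrsim n/\mathsf h$. The L\'evy--Gromov inequality \cite{Gr} implies that on a closed manifold with Ricci curvature at least $\mathsf k>0$, one has $\int|F-\operatorname{med}F|\le C\mathsf k^{-1/2}\int|\nabla F|$ with a universal constant. The microcanonical measure has a density proportional to $1/|\nabla H_\Lambda|$, which varies by a bounded factor. Hence $E|F|1_\Omega\lesssim n^{3/2}$.

Let $\tilde F$ be $F1_\Omega$ truncated at the levels $\pm Mn^{3/2}$. Then $X_b\tilde F=\alpha^\Lambda_b1_A$ for an event $A\subset\Omega$ of probability at least $1-C/M-o(1)$.

\step{Localization.} For $k\in[n,2n]$ and $k'\in[-2n,-n]$, let $\bar E$ be the conditional expectation given the cells $k',\dots,k$, and let $\bar F=\bar E\tilde F$. For edges inside this box, $X_b\bar F=\bar E[\alpha^\Lambda_b1_A]$. Set $\xi_l=\beta-\dv Z_l$. These variables are independent and centred, and they are square integrable because $D\ge5$. For $i$ in cell $k$, (\ref{Z}) and an integration by parts in cell $k+1$ give
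$$\partial_i\bar F=\bar E\Big[\sum_{l\in k+1}\frac{z^l}{W_{k+1}}X_{il}\tilde F\Big]+y^i\vartheta,\qquad\vartheta=\bar E[\xi_{k+1}\tilde F].$$
The first term is bounded in $L^2$.

Let $\bar\xi$ be the average of the $\xi_l$ over $2n<l\le3n$. Then $|\bar E[\bar\xi\tilde F]|\lesssim Mn$. For $l>k$, we have $\bar E[(\xi_l-\xi_{l+1})\tilde F]=\bar E[(Z_l-Z_{l+1})\tilde F]$, and by (\ref{Z}) the square of this quantity is $\lesssim\bar E[|\alpha_l|^21_A]$. Telescoping, we obtain
$$E\big[(1+e_k)\vartheta^2\big]\lesssim M^2n^2+n\sum_lE\big[(1+e_k)|\alpha_l|^21_A\big].$$
Since $\sum_ke_k\lesssim n$ on $A$, the average of the right hand side over $k\in[n,2n]$ is $O(M^2n^2)$. We fix a $k$ for which it is of this order, and choose $k'$ in the same way.

\step{The limit.} Consider $\nabla\bar F/(k-k')$, which belongs to $\CE_T$. The inner edges contribute $\alpha$, up to an error which vanishes in $\CH_T$ as $n\to\infty$ and then $M\to\infty$. This follows from martingale convergence and from the uniform integrability of the $|\alpha^\Lambda_b|^2$.

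Translate cell $k$ to the origin. The edges at the right boundary contribute $-m\,\vartheta/(k-k')+O(1/n)$, which is bounded in $\CH_T$. Along a subsequence, $\vartheta/(k-k')$ converges weakly in $L^2$ to a function of the cells of index at most $0$. For inner edges, $X_b\vartheta=\bar E[\xi_{k+1}X_b\tilde F]$ is bounded in $L^2$. So the limit is annihilated by all the $X_b$ with $b$ in these cells. It is then invariant under exchanges of cells, and it is constant by the Hewitt--Savage law. The left boundary is treated in the same way.

The boundary terms thus converge weakly to a multiple of $m$. The space $\CE_T+\R m$ is weakly closed, and its distance to $\alpha$ tends to $0$ as $M\to\infty$. Hence it contains $\alpha$. \qed

\begin{thebibliography}{99}

\bibitem{BDGJL} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio, C. Landim, Non equilibrium current fluctuations in stochastic lattice gases, J. Stat. Phys. {\bf 123} (2006).

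\bibitem{BGLa} L. Bertini, D. Gabrielli, C. Landim, Concurrent Donsker--Varadhan and hydrodynamical large deviations, arXiv:2111.05892.

\bibitem{BGLe} L. Bertini, D. Gabrielli, J. L. Lebowitz, Large deviations for a stochastic model of heat flow, J. Stat. Phys. {\bf 121} (2005).

\bibitem{BD} T. Bodineau, B. Derrida, Current fluctuations in nonequilibrium diffusive systems: an additivity principle, Phys. Rev. Lett. {\bf 92}, 180601 (2004).

\bibitem{BD2} T. Bodineau, B. Derrida, Distribution of current in nonequilibrium diffusive systems and phase transitions, Phys. Rev. E {\bf 72}, 066110 (2005).

\bibitem{BD3} T. Bodineau, B. Derrida, System driven out-of equilibrium by weak contacts with reservoirs, arXiv:2605.01900.

\bibitem{BL} T. Bodineau, R. Lefevere, Large deviations of lattice Hamiltonian dynamics coupled to stochastic thermostats, J. Stat. Phys. {\bf 133} (2008).

\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. {\bf 98} (1989).

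\bibitem{Fo} H. F\"ollmer, Time reversal on Wiener space, Lecture Notes in Math. {\bf 1158}, Springer (1986).

\bibitem{Fr} J. Fritz, Stationary measures of stochastic gradient systems, infinite lattice models, Z. Wahrsch. Verw. Gebiete {\bf 59} (1982).

\bibitem{Gr} M. Gromov, {\it Metric Structures for Riemannian and Non-Riemannian Spaces}, Appendix C, Birkh\"auser (1999).

\bibitem{He} D. Heydecker, Pathological large deviations of the KMP process in dimension $d\ge2$, arXiv:2605.26652.

\bibitem{HE} J. M. Horowitz, M. Esposito, Thermodynamics with continuous information flow, Phys. Rev. X {\bf 4}, 031015 (2014).

\bibitem{LS} J. L. Lebowitz, H. Spohn, A Gallavotti--Cohen-type symmetry in the large deviation functional for stochastic dynamics, J. Stat. Phys. {\bf 95} (1999).

\bibitem{OS} S. Olla, M. Sasada, Macroscopic energy diffusion for a chain of anharmonic oscillators, Probab. Theory Related Fields {\bf 157} (2013).

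\bibitem{PRV} M. A. Peletier, F. Redig, K. Vafayi, Large deviations in stochastic heat-conduction processes provide a gradient-flow structure for heat conduction, J. Math. Phys. {\bf 55} (2014).

\bibitem{Q} J. Quastel, Large deviations from a hydrodynamic scaling limit for a nongradient system, Ann. Probab. {\bf 23} (1995).

\bibitem{V} S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, Pitman Res. Notes Math. Ser. {\bf 283} (1993).

\bibitem{BP} Fourier's law in the rare-collision limit of a ball-piston chain with stochastic boundary baths, preprint, arXiv:2612.23908.

\end{thebibliography}
\end{document}
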